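\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\dd}{\mathsf d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Vortex sheets for the lake equations]{Vortex sheets of distinguished sign for the lake equations in arbitrary domains}
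\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Delort's existence theorem to the lake equations. The domain is any connected open subset of the plane, and the depth is any positive function which is smooth in the interior. Every initial velocity of finite energy whose vorticity is a finite nonnegative measure gives rise to a global weak solution with nonnegative vorticity. Its energy exceeds the initial one by an arbitrarily small amount at most. As a consequence, axisymmetric vortex sheets of distinguished sign exist globally for the three-dimensional Euler equations, with no restriction on their support. We also show that over a sloping bottom, solutions in this class are not unique, even for bounded initial vorticity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The depth-averaged velocity $v$ of an ideal fluid in a shallow basin, of horizontal extent $\Omega\subset\R^2$ and depth $b(x)>0$, is governed by the lake equations
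\begin{equation}\label{lake}
\left\{\begin{aligned}
&\partial_t(bv)+\div(bv\otimes v)+b\nabla p=0,\qquad \div(bv)=0&&\text{in }\R_+\times\Omega,\\
&bv\cdot\nu=0&&\text{on }\R_+\times\partial\Omega,\\
&v(0,\cdot)=v^0&&\text{in }\Omega.
\end{aligned}\right.
\end{equation}
Two lakes give back the Euler equations exactly. A constant depth describes planar flows, and the half-plane $\{(z,r):r>0\}$ with $b=r$ describes axisymmetric flows without swirl. In every lake the vorticity $\om=\curl v$ is transported as a measure, and the potential vorticity $q=\om/b$ is constant along trajectories.

For bounded $q$ and smooth lakes, well-posedness is due to Levermore, Oliver and Titi \cite{LOT}, and to Bresch and M\'etivier \cite{BM} when the depth vanishes at the shore. Lacave, Nguyen and Pausader \cite{LNP} proved that these solutions are stable under perturbations of $(\Omega,b)$, and deduced existence for singular shores and rough bottoms. Over a flat bottom the existence theory goes much further: Delort \cite{De1} constructed solutions when the vorticity is a nonnegative measure in $H^{-1}$, a class which contains vortex sheets.

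Delort's argument does not survive a slope. Approximate solutions may concentrate energy in small vortices. For constant $b$ the resulting defect is absorbed by the pressure, but otherwise it leaves a force parallel to $\nabla b$. Delort himself showed in the axisymmetric case that the natural approximations either converge strongly or converge to a field which is not a solution \cite{De2}, and Jiu and Xin showed that concentration cannot be confined to the axis \cite{JX}. Existence is known for $\om/r$ in $L^1\cap L^p$, $p>1$ \cite{JWY,NS}, and in $L(\log L)^\alpha$, $\alpha>1/2$ \cite{CI}. The case of measures is described in \cite{JWY} as an outstanding open problem. For a flat bottom, and without requiring a sign of the solution, there are also the constructions of Wiedemann \cite{Wi} and of Bru\`e, Colombo and Kumar \cite{BCK}, and the recent preprint of Li \cite{Li}.

{\it We prove that solutions with nonnegative measure vorticity exist in every lake whose depth is smooth in the interior.} No condition is placed on the shore, on the islands, on the behavior of $b$ at the shore, on its critical points, or on the support of the vorticity.

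\subsection{Weak formulation and assumptions}
Our only assumption on the lake is the following.
\begin{itemize}
\item[(H)] $\Omega\subset\R^2$ is open and connected, $b\in C^\infty(\Omega)$, and $b>0$ in $\Omega$.
\end{itemize}
Let $\Hc$ be the closure in $L^2(\Omega,b\,dx)$ of the fields $\Phi/b$, where $\Phi\in C_c^\infty(\Omega)$ is divergence free. Membership in $\Hc$ expresses the divergence and tangency conditions in \eqref{lake}. The energy is $E(v)=\frac12\int_\Omega b|v|^2$. We use the interior velocity formulation of \cite{LNP}.

\begin{definition}
A weakly continuous map $v:[0,\infty)\to\Hc$ is a global weak solution of \eqref{lake} if, for all $t\ge0$ and all divergence-free $\Phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{weak}
\int_\Omega (v(t)-v^0)\cdot\Phi\,dx=\int_0^t\!\!\int_\Omega (bv\otimes v):\nabla\Bigl(\frac\Phi b\Bigr)dx\,ds .
\end{equation}
It is a {\em Delort solution} if in addition $\curl v(t)$ is, for every $t$, a nonnegative measure whose mass is at most that of $\curl v^0$.
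\end{definition}

\subsection{Main results}

\begin{theorem}\label{main}
Assume (H). Let $v^0\in\Hc$ be such that $\om^0=\curl v^0$ is a finite nonnegative measure, and let $\e>0$. Then \eqref{lake} has a Delort solution such that $E(v(t))\le E(v^0)+\e$ for all $t\ge0$, and $v(t)\to v^0$ strongly in $\Hc$ as $t\to0$.
\end{theorem}

In the axisymmetric case the equations also hold across the axis. The next statement covers, for instance, the spherical sheet left by an impulsively started ball.

\begin{theorem}\label{axi}
Let $\om^0$ be a finite nonnegative measure on $\{r>0\}$ whose axisymmetric Biot--Savart velocity $u^0$ belongs to $L^2(\R^3)$, and let $\e>0$. Then the Euler equations in $\R^3$ have a global weak solution $u$, axisymmetric and without swirl, whose azimuthal vorticity is a finite nonnegative measure at every time. Moreover $\|u(t)\|_{L^2}\le\|u^0\|_{L^2}+\e$, and $u(t)\to u^0$ in $L^2$ as $t\to0$.
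\end{theorem}

The last result shows that the uniqueness theorems of \cite{LOT,BM,LNP} do not extend to Delort solutions.

\begin{theorem}\label{nonuniq}
In Theorem \ref{main}, suppose that $\om^0/b$ is bounded and that $\om^0\nabla b$ does not vanish almost everywhere. Then there are infinitely many Delort solutions with initial velocity $v^0$.
\end{theorem}

Unlike Delort, we do not obtain $\e=0$, and we do not claim that our solutions are limits of smooth unforced flows.

The proof turns the obstruction into a tool. A vortex of mass $\Gamma$ and size $d$ drifts along the level lines of $b$ with velocity close to
\[
\Gamma\log(1/d)\,\beta,\qquad \beta:=-\frac{\nabla^\perp b}{4\pi b}.
\]
This is Richardson's law \cite{Ri}, justified in \cite{DVS,HLM}. The drift of a cluster of vortices is thus set by its size. Its size can in turn be controlled by the drifts of smaller clusters inside it, and so on. An infinite hierarchy of this kind has finite energy and moves at a prescribed speed without any external force. We use such hierarchies to dilute the vorticity wherever it is large in
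\[
U:=\{\nabla b\ne0\}.
\]
This removes the energy defect in $U$. Outside $U$ the defect is harmless, by Delort's argument in the form given by Schochet \cite{Sc}.

Untreated vorticity keeps entering from the shore and from the critical set of $b$, and its drift has no a priori bound. Each dilution must therefore be shielded by faster dilutions around it, which are shielded in their turn. This recursion makes the construction local, and it is the reason why no geometric hypothesis is needed.

Small fast vortices carry the error in the convex integration scheme of \cite{BCK}, where they have both signs. Control of point vortices was studied by Dorsz and Glass \cite{DG}. The shielding estimate adapts the confinement method of Marchioro \cite{Ma} and of Iftimie, Sideris and Gamblin \cite{ISG}.

\section{The approximate system}

The proof of Theorem \ref{main} is organized as follows:
\begin{itemize}
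\item in this section we regularize the Biot--Savart law and allow small errors;
\item in Section \ref{sec3} we condense a part of a bounded vorticity into steerable clusters, and evaporate them again;
\item in Section \ref{sec4} we use them either to lower $\sup q$ locally or to dissipate an entropy;
\item in Section \ref{sec5} we schedule these operations and pass to the limit.
\end{itemize}
It is enough to work for $t\in[0,1]$, and then to restart at $t=i$ with $\e2^{-i-1}$. We assume $\mm:=\om^0(\Omega)>0$. Constants in $\lesssim$ may depend on the lake, on $\mm$, on $E(v^0)$ and on the compact set where we work.

\subsection{The Biot--Savart law}
Fix $0\le\zeta\in C_c^\infty(\Omega)$ with integral one. Each test field is $\Phi=-\nabla^\perp\varphi$ for a unique smooth $\varphi$ with $\int\zeta\varphi=0$. Let $\Xc\subset H^1_{\rm loc}(\Omega)$ be the completion of these $\varphi$ for the norm $(\int b^{-1}|\nabla\varphi|^2)^{1/2}$. Then $v^0=-b^{-1}\nabla^\perp\psi^0$ with $\psi^0\in\Xc$. For compactly supported $f\in H^{-1}$, define $Gf\in\Xc$ by $\langle Gf,\varphi\rangle_\Xc=\langle f,\varphi\rangle$, so that $-\div(b^{-1}\nabla Gf)=f-\langle f,1\rangle\zeta$.

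\begin{lemma}
On compact sets, $G$ has a symmetric kernel with $|\nabla^iG|\lesssim|x-y|^{-i}$ for $i=1,2$, and $K:=-b(x)^{-1}\nabla_x^\perp G$ satisfies
\begin{equation}\label{K}
K(x,y)=\frac{(x-y)^\perp}{2\pi|x-y|^2}+\beta(x)\log\frac1{|x-y|}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
We have $\div(b^{-1}\nabla(\sqrt b f))=b^{-1/2}(\Delta f-f\sqrt b\,\Delta b^{-1/2})$. Hence the function $G_0=\frac1{2\pi}\sqrt{b(x)b(y)}\log\frac1{|x-y|}$, cut off near the diagonal, solves $-\div(b^{-1}\nabla_xG_0)=\delta_y$ up to a term bounded in $L^3$. It follows that $G-G_0$ is bounded in $H^1_{\rm loc}$, and then in $W^{2,3}_{\rm loc}$, uniformly in $y$. This gives \eqref{K} and, by symmetry, the bound on $\nabla G$. Interior estimates on $B(x,|x-y|/2)$, applied to $G$ and to $\nabla_yG$, bound the second derivatives.
\end{proof}

Let $\rho_\delta$ be a radial mollifier. Let $G_\delta$ be $G$ mollified in both variables, and $K_\delta=-b(x)^{-1}\nabla_x^\perp G_\delta$. The derivative bounds persist, and
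\begin{equation}\label{sym}
K_\delta(x,y)+K_\delta(y,x)=2\beta(x)\Lambda(x,y)+O(1),\qquad \Lambda:=1+\log_+\frac1{|x-y|+\delta}.
\end{equation}
We measure the energy at small scales by the Hilbert seminorms
\[
\|\nu\|_m^2:=\sum_{l\ge m,\ 2^{-l}\ge\delta}\ \sum_S\nu(S)^2,
\]
where $S$ runs over the dyadic squares of side $2^{-l}$. For $\nu\ge0$ and $m\ge4$,
\begin{equation}\label{tail}
\iint(\Lambda-m)_+\,d\nu\,d\nu\lesssim\|\nu\|_m^2\lesssim\iint_{|x-y|\le2^{1-m}}\Lambda\,d\nu\,d\nu .
\end{equation}

\subsection{Approximate solutions}
Let $\Omega_n\Subset\Omega$ exhaust $\Omega$, and let $\kappa\in C_c^\infty(\Omega;[0,1])$ equal $1$ near $\overline\Omega_n$. Put $\mu=b\,dx/\kappa$. The $n$-th approximate vorticity $\om(t)\ge0$ is the sum of an {\it ambient} part $q(t)\mu$ and of finitely many point masses $\gamma_i\delta_{x_i}$, called {\it leaves}. Initially it is a fine mollification of $1_{\Omega_n}\om^0$. We set
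\[
\psi=\psi^0+G(\rho_\delta*\om-1_{\Omega_n}\om^0),\qquad v_n=-\frac{\nabla^\perp\psi}b,\qquad u=-\frac\kappa b\nabla^\perp(\rho_\delta*\psi).
\]
The ambient part is transported by $u$. This field is smooth and preserves $\mu$, so $q$ is constant along trajectories. The leaves move by $\dot x_i=u(x_i)+r_i$, with residuals $r_i$ to be chosen. The energy $E=E(v_n)$ satisfies
\begin{equation}\label{dE}
\dot E=\sum\gamma_i\,r_i\cdot\nabla(\rho_\delta*\psi)(x_i).
\end{equation}
At finitely many times we also move or delete some mass instantaneously. The {\it error} of the approximation is the sum of $\int_0^1\sum\gamma_i|r_i|\,dt$, of the costs of these moves (mass times distance), and of the deleted masses.

After $\Omega_n$, $\kappa$ and the initial mollification, we choose three large integers $J$, $k^*$, $\bar k$, in this order, and we put
\[
N=2^{560},\qquad \delta=\exp\bigl(-(3N/4)^{\bar k}\bigr).
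\]
A quantity is {\it negligible} if, for fixed $J$, the choice of $k^*$ and $\bar k$ makes it as small as we wish.

We assume for now that $E\le E(v^0)+1$; this is verified in Section \ref{sec5}. Let $\Kc$ be compact, and let $\chi_\Kc$ be a fixed cut-off equal to $1$ near $\Kc$, with $n$ so large that it is supported in $\Omega_n$. Since $0\le\rho_\delta*\om\le\curl v_n$, the function $\rho_\delta*(\chi_\Kc\om)$ is bounded in $H^{-1}$. Together with interior elliptic estimates, this gives on $\Kc$
\begin{gather}
u=\int K_\delta(\cdot,y)\chi_\Kc(y)\,d\om(y)+u_\Kc,\qquad\|u_\Kc\|_{C^2(\Kc)}\lesssim1,\label{loc}\\
\iint\Lambda\,d(\chi_\Kc\om)\,d(\chi_\Kc\om)\lesssim1,\qquad \om(B(x,\varrho))\lesssim|\log\varrho|^{-1/2}\quad(\delta\le\varrho\le\tfrac12).\label{noatom}
\end{gather}

\section{Condensation and evaporation}\label{sec3}

Fix a compact set $\Kc\subset U$ and a large number $Q$. We work in one of finitely many orientation-preserving charts in which $\beta=e_2$. If $A_x$ is the differential of the inverse chart, \eqref{K} becomes
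\begin{equation}\label{Kchart}
K(x,y)=A_x^{-1}\frac{(A_x(x-y))^\perp}{2\pi|A_x(x-y)|^2}+e_2\log\frac1{|x-y|}+O(1).
\end{equation}
A {\it parcel} is a set of leaves of equal mass $\gamma$. We denote its measure by $P$ and its mass by $M$. We assume that the part $w$ of $u$ which is not created by the parcel satisfies, within distance $Q^{-0.01}$ of the parcel,
\begin{equation}\label{calm}
|w|\lesssim Q^{1/2},\qquad|w(x)-w(y)|\lesssim Q|x-y|\Bigl(1+\log_+\frac1{|x-y|}\Bigr).
\end{equation}
Given {\it commands} $c_i(t)>0$, we define the residuals by requiring
\begin{equation}\label{leaf}
\dot x_i=w(x_i)+\sum_{l\ne i}\gamma K(x_i,x_l)+c_ie_2 .
\end{equation}

\subsection{Steering a cluster}
A {\it cluster} is a leaf, or a union of $N$ clusters of equal mass, its {\it children}. Consider a cluster with mass $\Gamma$, barycenter $X$ and a Lipschitz command $c(t)$. Put $Y=c/\Gamma$. Let $F$ be the velocity created at its leaves by $w$ and by the leaves outside it. We shall require
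\begin{equation}\label{R}
Y\ge\Gamma^{-1/2},\qquad|\dot Y|+|F|\le e^{Y/10},\qquad|F(x)-F(x')|\le e^{Y/10}|x-x'|^{1/2}.
\end{equation}

A cluster other than a leaf is steered in successive {\it turns}. It has a small nominal size $d(t)\ge\frac12e^{-Y/2}$, which is affine during each turn. At the start $t_0$ of a turn, put $d_0=d(t_0)$, $A=A_{X(t_0)}$ and $\vartheta=\vartheta_0\min(1,Yd_0)$, where $\vartheta_0$ is a small constant. Describe the barycenters $X_j$ of the children by $y_j=A(X_j-X)/d_0$. We require $y(t_0)$ to be within $\vartheta$ of the circle $\Cc$ of collinear relative equilibria of Appendix \ref{appA}.

Choose a final size $d_1$ with $|d_1/d_0-1|\le\vartheta$, and a target in $(d_1/d_0)\Cc$. Lemma \ref{control}, in the time variable $\Gamma(t-t_0)/d_0^2$, gives a control $a$ leading to this target. The children receive the commands
\begin{equation}\label{child}
c_j=c-\Bigl(1-\frac1N\Bigr)\Gamma\log\frac1d+\frac{\Gamma a_j}{d_0|Ae_2|}.
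\end{equation}
For a constant $\epsilon_0\ll\vartheta_0$, we shall also require
\begin{equation}\label{N}
\operatorname{osc}F+(|F|+c)d+\Gamma\le\epsilon_0\min(\Gamma/d,c),\qquad|\dot c|\,d^2\le\epsilon_0\Gamma c .
\end{equation}
A {\it ring} is a leaf, or a steered cluster whose children are rings and whose turns all aim at $d_1=e^{-Y(t_0)/2}$. For a ring of small mass, \eqref{N} follows from \eqref{R}.

\begin{lemma}\label{ring}
Consider a steered cluster of small mass whose children are rings. As long as \eqref{R} and \eqref{N} hold, the steering can be continued, the children stay at mutual distances comparable to $d$, and
\begin{equation}\label{obey}
\dot X=(\text{mean of }F)+ce_2+O(\Gamma).
\end{equation}
The size $d$ can be changed at a speed comparable to $\min(\Gamma/d,c)$, and a ring can remain a ring. The subclusters $i$ generations below have commands $\lesssim(2/3)^ic$. Pairs of distinct leaves in a common such subcluster contribute $\lesssim(2/3)^i\Gamma c$ to $\iint\Lambda\,dP\,dP$, and the other pairs are at distance at least $\exp(-N^iY)$. No constant depends on the number of generations.
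\end{lemma}

\begin{proof}
For a leaf, \eqref{obey} holds with no error. Assume the lemma for the children, with error at most $C_*\Gamma/N$ in \eqref{obey}. We argue up to the first time at which their distances cease to be comparable to $d$.

The last term of \eqref{child} is at most $C\vartheta_0c$. Thus $c/3\le c_j\le2c$, and $c_j\le2c/3$ if the cluster is a ring. In particular $Y_j\ge NY/3$. The derivative of $Y_j$, and the size and Lipschitz constant of the field of the siblings, are $\lesssim e^{2Y}$. So the children satisfy \eqref{R}, and their diameters are at most $d^{10}$.

We may therefore treat the children as points in their mutual interaction, with error $O(\Gamma)$. By \eqref{Kchart}, the siblings contribute $(1-1/N)\Gamma\log(1/d)\,e_2$ to $\dot X_j$, which cancels the second term of \eqref{child}. They also contribute the planar interaction with matrix $A_X$, and an error $O(\Gamma)$. The planar terms and the $a_j$ sum to zero. This proves \eqref{obey} with error $(C+C_*/N)\Gamma\le C_*\Gamma$, if $C_*$ is large.

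A turn lasts $O(d^2/\Gamma)$, so $A_X$ changes by $O((|F|+c)d^2/\Gamma)$ during it. By \eqref{N}, $y$ solves \eqref{pv} with $|f|\lesssim\epsilon_0\min(1,Yd)$. By Lemma \ref{control}, $y$ stays near $\Cc$ and misses its target by much less than $\vartheta$. As $c$ and $d$ change little in a turn, the next turn can start.

The function $e^{-Y/2}$ varies at speed at most $\Gamma$, hence by $O(d^2)=o(\vartheta d)$ in a turn, so $d$ can follow it. Finally, the pairs which are first separated in a subcluster with mass $\Gamma'$ and command $c'$ have $\Lambda\lesssim c'/\Gamma'$, and contribute $\lesssim\Gamma'c'$. Summing gives the last assertions.
\end{proof}

\subsection{Grids and trees}
Set
\[
\eta=10^{-6},\qquad\ell=Q^{-0.95},\qquad k_*=\lfloor\eta\log_2Q\rfloor .
\]
In {\it reduced units}, lengths are measured in $\ell$, times in $1/Q$ and masses in $Q\ell^2=Q^{-0.9}$. We use these units for the rest of the section, except where we write ``physical''.

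Take nested grids whose {\it cells of level $j\ge0$} have sides $H_j=2^{-90j}$ in $x_1$ and $L_j=2^{-50j}$ in $x_2$. A {\it row} is a set of cells with the same range of $x_1$. Order the subcells of each cell first by $x_2$ and then by $x_1$. This defines, for each cell $R$, an order map $o_R:R\to[0,1]$ preserving normalized measure.

For $x$ in a cell $R$ of level $j$, put $S_j(x)=(x_1,\min_Rx_2+L_jo_R(x))$. Define $S_\theta$ for real $\theta$ by linear interpolation. If $R$ has level $\lceil\theta\rceil$, then $S_\theta(R)\subset R$, and the second component of $S_\theta$ on $R$ is an increasing affine function of $o_R$ with slope comparable to $L_{\lceil\theta\rceil}$.

Let $\Gc$ be the set of $x$ such that, in each cell $R\ni x$ of level $j\ge3k_*$, the two relative coordinates of $x$ and $o_R(x)$ lie in $[j^{-2},1-j^{-2}]$. Let $\Gc'$ be the set of $x\in\Gc$ such that $|R\cap\Gc|\ge|R|/2$ for all cells $R\ni x$. By the maximal inequality, the complement of $\Gc'$ has density $O(1/k_*)$. Averaging over translations, we can place the grids so that $\Gc'$ carries at least half of any given integrable density.

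Put $\Gamma_k=N^{-k}$, and call {\it $k$-cell} a cell of level $\lceil3.99k\rceil$. Its area is comparable to $2^{1.4k}\Gamma_k$.

\begin{lemma}\label{tree}
Let $k_*\le k_0\le k^*$. Let $R$ be a $k_0$-cell, and let $0\le g\lesssim1$ be supported in $R\cap\Gc$ with $\int g\ge2\Gamma_{k_0}$. There are $N^{\bar k-k_0}$ disjoint pieces of $g$ of mass $\Gamma_{\bar k}$, each lying in a $\bar k$-cell and marked by a point of $\Gc$ in that cell, with the following properties. Group the points, in the order $o_R$, into consecutive {\em blocks} of $N^{\bar k-k}$ points, $k_0\le k\le\bar k$. Then:
\begin{itemize}
\item[(i)] each block of generation $k$ lies in one cell of level $\lceil3.98k\rceil$;
\item[(ii)] no cell of level $\lceil4.02k\rceil$ meets two blocks of generation $k$;
\item[(iii)] the order interval between the $i$-th and $i'$-th points has area $\gtrsim|i-i'|\Gamma_{\bar k}$.
\end{itemize}
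\end{lemma}

\begin{proof}
We go from $k_0$ to $\bar k$ by jumps $k\to k'$ with $\sqrt k\le k'-k\le3\sqrt k$. Suppose that $I$ is an order interval in a $k$-cell, of mass $(1+1/k)\Gamma_k$. In each $k'$-cell meeting $I$, mark successive subintervals of $I$ of mass $(1+1/k')\Gamma_{k'}$. Separate them by gaps with the area of two cells of level $\lceil4.01k'\rceil$.

A gap has mass $\lesssim2^{-k'}\Gamma_{k'}$. The remainders in the $k'$-cells have total mass $\lesssim2^{-(k'-k)}\Gamma_k$. Since $1/k-1/k'\gtrsim k^{-3/2}$, we obtain at least $N^{k'-k}$ subintervals, and we keep exactly that many. At generation $\bar k$, choose each point in the first half, by mass, of its interval. The three properties follow because $k'-k=o(k)$.
\end{proof}

\subsection{The cascade}
A family of $k_0$-cells meeting $\Gc'$ is {\it admissible} if:
\begin{itemize}
\item its cells lie in distinct cells of level $\lfloor3.989k_0\rfloor$;
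\item the unit squares containing them are equal or at distance at least $100$;
\item their number is $\lesssim1/\Gamma_{k_0}$.
\end{itemize}

\begin{proposition}\label{cascade}
Assume \eqref{calm}. Consider an admissible family and a density $0\le g\lesssim1$ with $\int_{R\cap\Gc}g\ge2\Gamma_{k_0}$ on each of its cells.
\begin{itemize}
\item[(a)] A part of $g$, of mass $\Gamma_{k_0}$ in each cell, can be turned into one ring per cell.
\item[(b)] These rings, or a single such ring located anywhere, can then be turned into a density $f\lesssim2^{-1.4k_0}$.
\end{itemize}
Each operation takes a time $\lesssim2^{-140k_0}$ and has negligible error. During them:
\begin{itemize}
\item[(i)] The leaves issued from a unit square stay within distance $2$ of their barycenter. An ambient particle which ends within $3$ of this barycenter started within $4$ of it.
\item[(ii)] Leaves and nearby ambient particles move by a physical distance $\lesssim Q^{-1/2}2^{-140k_0}$.
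\item[(iii)] In physical units, $\iint\Lambda\,dP\,dP\lesssim MQ^{0.05}$. Up to a negligible term, $\|P\|_m\le\varpi_Q(m)$, where $\varpi_Q(m)\to0$ as $m\to\infty$ and $\varpi_Q$ does not depend on $k_0$ or $n$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it The ideal motion.} Apply Lemma \ref{tree} in each cell, and replace the piece marked by $x$ with a leaf at $S_{3\bar k}(x)$. We label this leaf by $x$. Blocks become clusters. Condensation runs through stages $k=\bar k-1,\dots,k_0$, with parameters
\[
t_k=2^{-140k},\qquad s=\Gamma_k/H_{3k}=2^{-290k},\qquad D=2^{-355k}.
\]
At the start of stage $k$, the blocks of generation $k+1$ are rings. The $N$ rings in a block of generation $k$ form a {\it family}. The stage has three phases of duration $t_k$.
\begin{itemize}
\item[1.] The ideal position of each ring is the mean of $S_\theta$ over its labels, and $\theta$ decreases linearly from $3k+3$ to $3k$.
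\item[2.] In each family, the ideal $x_2$ coordinates move linearly to $z+D\xi_j$, with $\xi$ as in Appendix \ref{appA}. Here $z$ is their mean. For $k=k_0$ we take instead the mean of the second component of $S_{3k_0}$ over $R\cap\Gc$.
\item[3.] Each family is steered as one cluster and contracted to a ring. Its ideal position is the mean of those of its children.
\end{itemize}
A {\it body} is a ring in phases 1 and 2, and a family in phase 3. Its command is its ideal velocity plus a common drift $C2^{-10k}$, with $C$ so large that all commands are comparable to $2^{-10k}$. Jumps of the commands are replaced by linear ramps of physical duration $\Gamma^{50}$, where $\Gamma$ is the physical mass of the body. The motion during a ramp is far below all the errors considered here. We have $Y\approx\ell^{-1}2^{550k}\in[\Gamma^{-1/2},\Gamma^{-2}]$, and the other quantities in \eqref{R} are bounded by powers of $1/\Gamma$ as long as \eqref{boot} below holds. So \eqref{R} is satisfied.

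For evaporation, apply Lemma \ref{tree} to $4\Gamma_{k_0}|R|^{-1}1_{R\cap\Gc}$, and run the corresponding ideal motion backwards. Each ring is expanded to size $D|Ae_2|$, and a last turn aims at the ideal positions of its children. By Lemma \ref{tree}(i), this target is within $O(2^{-3k})$ of $\Cc$. Each family starts the reverse of phase 2 as soon as its last turn ends, and then waits for the others.

\smallskip\noindent
{\it Geometry of the ideal motion.} By Lemma \ref{tree}(iii) and the definition of $\Gc$, the families in a row of level $\lceil\theta\rceil$ occupy intervals in $x_2$ at mutual distances $\gtrsim s$. Different rows are separated by $\gtrsim k^{-2}H_{3k}$. Hence a ball of radius $\varrho\ge s$ contains a mass
\begin{equation}\label{ball}
\lesssim\varrho\,(\varrho+H_{3k}).
\end{equation}

For two labels $x,y$, let $j=j(x,y)$ be the least level $j\ge3k_0$ which separates them. If they belong to different bodies in stage $k$, then $j\le4.02k+6$ by Lemma \ref{tree}(ii). We claim that the ideal distance $\varrho$ between these bodies satisfies
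\begin{equation}\label{dist}
\varrho\gtrsim j^{-2}H_j,\qquad\text{and}\qquad \varrho\lesssim H_{3k}+L_j\min(1,H_j/H_{3k})\quad\text{if }j>3k_0 .
\end{equation}
The upper bound holds because the labels of both bodies lie in a common cell of level $\min(j-1,\lceil3.98k\rceil)$. For the lower bound, let $i=\lceil\theta\rceil$.
\begin{itemize}
\item If $j>3.98k$, then $\varrho\gtrsim D\ge H_j$.
\item If $i<j\le3.98k$, the margin for the order map gives $\varrho\gtrsim j^{-2}L_jH_j/H_i\ge H_j$.
\item If $j\le i$ and the two cells of level $j$ are in different rows, then $\varrho\ge j^{-2}H_j$.
\item If $j\le i$ and they are in the same row, the margins in $x_2$ at levels $j$ and $i$ give $\varrho\gtrsim\max(j^{-2}L_j-2L_i,\,i^{-2}L_i)\gtrsim j^{-4}L_j$.
\end{itemize}

\smallskip\noindent
{\it The actual motion.} Let $e_B$ be the barycenter of a body $B$ minus its ideal position. We argue as long as, for all pairs of bodies,
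\begin{equation}\label{boot}
|e_B-e_{B'}|\le\tfrac1{10}\,(\text{ideal distance between $B$ and $B'$}).
\end{equation}
Then \eqref{ball} also holds for the actual configuration.

Take two points at distance $\varrho$, each of which is a leaf or is at distance $\gtrsim s$ from the parcel. The velocities created there by everything except their own families differ by
\begin{equation}\label{diff}
\lesssim k(\varrho+H_{3k}).
\end{equation}
For $w$, this follows from \eqref{calm} and $\log Q\lesssim k$. For the parcel, use $|K|\lesssim|x-y|^{-1}$ within distance $2\varrho$ and $|\nabla K|\lesssim|x-y|^{-2}$ beyond, and sum over dyadic annuli with \eqref{ball}.

The ideal distance between siblings is $\gtrsim s$, except when it varies linearly between such a value and one comparable to $D$. So the field of the siblings has time integral $\lesssim k\Gamma_kt_k/s=kH_{3k}t_k$.

In phase 3 we have $\min(\Gamma_k/d,c)\gtrsim2^{-205k}$, while the left side of \eqref{N} is $\lesssim kH_{3k}$. Lemma \ref{ring} applies, and contraction or expansion takes a time $\lesssim D^2/\Gamma_k=2^{-150k}\ll t_k$. The last turn of an expansion misses its target by $\lesssim kH_{3k}D^2/\Gamma_k$.

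Consequently, if $j=j(x,y)>3k_0$, stage $k$ changes the relative error of the bodies containing $x$ and $y$ by
\[
\lesssim2^{-139k}\bigl(2^{-270k}+2^{-50j}\min(1,2^{270k-90j})\bigr).
\]
The sum over all $k$ with $j\le4.02k+6$ is $\lesssim2^{-96j}$, the largest term being near $k=j/3$. If $j=3k_0$, there is an additional term $C2^{-139k_0}|x-y|$.

When a family becomes a body, the errors of its children are averaged. When it splits, they inherit its error. Thus $|e_B-e_{B'}|$ is at most the maximum of the above bounds over $x\in B$, $y\in B'$. By \eqref{dist}, this is $o(1)$ times the ideal distance as $Q\to\infty$. In particular, at the start of phase 3 each family is as close to $\Cc$ as required.

When evaporation follows condensation, the two ideal positions of a ring of generation $k_0$ differ only in $x_1$, by at most $H_{\lceil3.99k_0\rceil}$. Labels from different cells have $j\le3.989k_0$, so this difference is also $o(j^{-2}H_j)$. Hence \eqref{boot} never fails.

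\smallskip\noindent
{\it Conclusion.} At the end of evaporation, \eqref{boot} shows that a ball of radius $L_{3\bar k}$ contains a mass $\lesssim2^{-1.4k_0}L_{3\bar k}^2$. Spreading each leaf over such a ball gives $f$. This move and the initial one are negligible.

By Lemma \ref{ring}, the commands of the leaves are $O((2/3)^{\bar k})$ and their distances are at least $\exp(-O((2N/3)^{\bar k}))$, with constants independent of $\bar k$. The residual consists of the command, of the self-interaction $O(\gamma\log(1/\delta))=O((3/4)^{\bar k})$, and of the differences $K-K_\delta=O(\delta|x-y|^{-2})$. It is therefore negligible, and so is the self-energy of the leaves.

The first part of (i) follows from \eqref{boot}. The second follows from \eqref{diff}, applied to a particle at distance between $3$ and $4$, since $\sum kt_k\ll1$.

For (ii), the bodies have physical speed $\lesssim Q^{1/2}$, and so do the particles at distance $\gtrsim s$ from them. A ball of radius $s$ meets a bounded number of bodies, so it contains a concentric annulus of width $\gtrsim s$ at distance $\gtrsim s$ from them. A particle at the center needs a physical time $\gtrsim\ell sQ^{-1/2}$ to cross this annulus. Its physical displacement in stage $k$ is thus $\lesssim\ell s+Q^{-1/2}t_k$.

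For (iii), pairs within a body contribute $\lesssim MQ\ell2^{-10k}$ by Lemma \ref{ring}. By \eqref{ball}, pairs from different bodies at physical distance at most $2^{1-m}$ contribute $\lesssim M(Qm4^{-m}+k2^{-540k})$. Taking $m\approx\log_2Q$ gives the first bound. These estimates also make $\|P\|_m$ small when $m$ and $k$ are large. When $k$ is bounded, we use the last part of Lemma \ref{ring}.
\end{proof}

\section{Dilution of a bounded vorticity}\label{sec4}

We return to physical units, and set
\[
\sigma=10^{-4},\qquad h=Q^{-3\sigma/2},\qquad\tau=Q^{-0.91}.
\]
For $3\le s_0\le Q^{1/2}$, define two entropies of the ambient vorticity:
\begin{gather*}
\Psi=\int\phi(q)\,d\mu,\qquad\phi'(s)=\bigl((\log s_0)^{-1/3}-(\log s)^{-1/3}\bigr)1_{s>s_0},\\
\Psi_1=\int\phi_1(q)\,d\mu,\qquad\phi_1'(s)=\log(1+s),
\end{gather*}
with $\phi(0)=\phi_1(0)=0$. Both are invariant under transport. Moreover $0\le\Psi\le\mm(\log s_0)^{-1/3}$, however large $q$ is.

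Let $Z$ be a set whose $2h$-neighborhood $Z^+$ lies in a compact set $\Kc\subset U$. On a time interval of length $\tau$, we write
\begin{equation}\label{split}
\om=q^r\mu+P+W .
\end{equation}
The {\it reserved} density $q^r$ is transported, and is initially at most $Q$. Our parcels $P$ are taken from it and returned to it. The measure $W\ge0$ is everything else, and other operations may act on it. We say that $Z$ is {\it shielded} as long as $W$ has no mass in $Z^+$ and no other operation acts there. The {\it work} of an operation is its contribution to the change of $E$, through \eqref{dE} and through instantaneous modifications.

\begin{proposition}\label{slot}
Let $Q$ be large, depending on $\Kc$. As long as $Z$ is shielded, one can operate within distance $h$ of $Z$, with one parcel at a time and with negligible error, so that:
\begin{itemize}
\item[(i)] $q^r\le2Q$, $\iint\Lambda\,dP\,dP\le Q^{-0.008}$, and $\|P\|_m\le\varpi_Q(m)$ up to a negligible term. Mass is removed only where $q\ge Q^{0.9}$ remains afterwards.
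\item[(ii)] No parcel is left at the end. Either $q\le2^{-100}Q$ at all points at distance more than $h$ from the complement of $Z$ {\em (success)}, or the operations have decreased $\Psi$ by at least $\tau Q^{\eta/5}$ {\em (failure)}.
\item[(iii)] The operations increase each of $\Psi$, $\Psi_1$ and $E+\Psi$ by at most $\tau Q^{-\eta/5}$. At intermediate times the same holds with $Q^{-0.004}$ added.
\end{itemize}
\end{proposition}

As long as $q^r\le2Q$, shielding and \eqref{loc} imply \eqref{calm}. We first describe a single operation.

\subsection{Transfers}
Let $0\le g\le q$ be supported within $h/2$ of $Z$, and let $m=\int g\,d\mu>0$. A {\it transfer} removes a part of $g$ of mass $M$, and later adds a density $f$ of the same mass. Call $g$ {\it heavy} if, in one of the charts, some translate of a $k_*$-cell carries a mass at least $16Q\ell^2\Gamma_{k_*}$.

\begin{lemma}\label{transfer}
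{\rm(a)} If $g$ is not heavy, there are $k\in[k_*,k^*]$, squares of side $\ell$ at mutual distances at least $100\ell$, and masses $\lesssim Q^{-0.9}$ attached to them with sum at least $2^{-k/5}m$, such that the following holds. Any subfamily of total mass $M\lesssim Q^{-0.9}$ can be transferred in time $\lesssim2^{-140k}/Q$, with $f\lesssim2^{-1.4k}Q$ and work $\lesssim MQ^{-\eta}$. The deposit lands on particles which started within $5\ell$ of these squares. Displacements are $\lesssim Q^{-1/2}2^{-140k}$. If $k<k^*$, then $m\ge Q\ell^2\Gamma_k$.

{\rm(b)} If $g$ is heavy, there is a transfer with $Q^{-0.901}\le M\le Q^{-0.9}$, of duration $\lesssim Q^{-0.92}$, with $f\lesssim Q^{1-1.4\eta}$ and work $\lesssim M(\log Q)^{-2/5}$. All but a fraction $Q^{-0.008}$ of the deposit lands where $q\le Q^{0.99}$. Displacements are $\lesssim Q^{-0.03}$.

In both cases the parcel satisfies the bounds of Proposition \ref{slot}(i).
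\end{lemma}

\begin{proof}
{\it Selection in case (a).} Keep a fixed fraction of $g$, lying in one chart and in $\Gc'$. For each point, stop at the first $k\in[k_*,k^*]$ for which its $k$-cell has reduced mass at least $2\Gamma_k$. A stopped cell has reduced mass $\lesssim\Gamma_k$.

If half of the mass stops, some generation $k$ carries a mass $\gtrsim m/k^2$. Passing to a subfamily with the separation required for admissibility loses a factor $\lesssim2^{0.14k}$. We then condense and evaporate by Proposition \ref{cascade}. Otherwise take $k=k^*$, keep well separated unit squares, and replace the unstopped part at once by its averages on $k^*$-cells. This move is negligible, and its work is $\lesssim M\ell Q^{1/2}$.

\smallskip\noindent
{\it The flight in case (b).} For a suitable position of the grid, one $k_*$-cell has reduced mass at least $2\Gamma_{k_*}$ in $\Gc'$. Condense it into a ring with barycenter $X$, and give this ring the command $V=Q^{0.89}$ for a time at most $L/V$, where $L=Q^{-0.03}$. Lemma \ref{ring} applies and gives the bounds on the parcel, since $MV\le Q^{-0.01}$.

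Let $\Nc$ be the ambient vorticity which starts within $Q^{-2\sigma}$ of the parcel. Whenever one of its particles has $|x_2-X_2|\ge Q^{-1.75}$, its speed is $\lesssim Q^{1/2}+MQ^{1.75}\ll V$, so $x_2-X_2$ decreases at rate at least $V/2$. The particle therefore spends a time at most $4\varrho/V$ in $\{Q^{-1.75}\le|x_2-X_2|\le\varrho\}$. The remaining part of $B(X,\varrho)$ has mass $\lesssim Q^{-0.75}\varrho$. Hence the time average of $\Nc(B(X,\varrho))$ over a full flight is $\lesssim\min(\varrho/L,Q\varrho^2)$, and the average of
\[
I(t)=\int\frac{d\Nc(y)}{|X-y|}
\]
is $\lesssim L^{-1}\log Q$. Stop the flight at a time $t_1$ with $I(t_1)\lesssim L^{-1}\log Q$, and evaporate the ring.

By Proposition \ref{cascade}(i), the ambient mass under the deposit is $\lesssim\ell I(t_1)\lesssim Q^{-0.92}\log Q$. So the mass deposited on $\{q>Q^{0.99}\}$ is $\lesssim Q^{-0.91}\log Q\ll MQ^{-0.008}$.

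\smallskip\noindent
{\it The work.} In both cases define $\Nc$ as above. Let $\psi_P,\psi_\Nc$ be the potentials of $P,\Nc$ for the kernel $G_\delta$, and write $u=u_P+u_\Nc+u'$ accordingly. Near the parcel, $u'$ and its gradient are $\lesssim Q^{4\sigma}$. Put $\mathcal E=\int(\frac12\psi_P+\psi_\Nc)\,dP$. Differentiating $\mathcal E$ and comparing with \eqref{dE}, we find that the work is, up to a negligible term,
\begin{equation}\label{work}
\mathcal E_{\rm end}-\mathcal E_{\rm start}-\iint u'\cdot\nabla(\psi_P+\psi_\Nc)\,dP\,dt-\iint(u_\Nc+u')\cdot\nabla\psi_P\,d\Nc\,dt .
\end{equation}
At the two ends, $P$ stands for the removed and the deposited density.

Symmetrization bounds $\int u'\cdot\nabla\psi_P\,dP$ by $CQ^{4\sigma}\iint\Lambda\,dP\,dP$. Also $|\nabla\psi_\Nc|\lesssim Q^{1/2}$. Thus the first integral in \eqref{work} is $\lesssim MQ^{-0.02}$. The second integrand is $\lesssim MQ$ during a cascade, and $\lesssim MQ^{1/2}(1+I)$ during the flight. So the second integral is $\lesssim M(2^{-140k}+Q^{-0.3})$. At the two ends, $\int\psi_P\,dP\lesssim MQ^{-0.4}$.

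It remains to estimate the change of $\psi_\Nc$ along the parcel. Let $\psi_\Nc^\varrho$ be $\psi_\Nc$ mollified at scale $\varrho$. We have $|\psi_\Nc-\psi_\Nc^\ell|\lesssim\ell Q^{1/2}$ and $|\partial_t\psi_\Nc^\ell|\lesssim Q+QM\log Q\lesssim Q$. With Proposition \ref{cascade}(ii), the change during a cascade is $\lesssim2^{-140k}+Q^{-0.4}$. This completes (a).

For the flight take $\varrho=L/(\log Q)^2$. Since $G$ is a positive multiple of the logarithm up to a Lipschitz term, and the logarithm is superharmonic, $\psi_\Nc^\varrho\le\psi_\Nc+O(\varrho\log Q)$. We use this at the start of the flight. At its end, $|\psi_\Nc-\psi_\Nc^\varrho|(X)\lesssim\varrho I(t_1)\lesssim1/\log Q$. In between, $|\partial_t\psi_\Nc^\varrho|\lesssim Q^{1/2}/\varrho$, which contributes $O(Q^{-0.3})$. By \eqref{noatom}, moving the point by $O(L)$ changes $\psi_\Nc^\varrho$ by
\[
\lesssim\Nc\bigl(B(X,\sqrt L)\bigr)\log(L/\varrho)+\sqrt L\lesssim(\log Q)^{-1/2}\log\log Q .\qedhere
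\]
\end{proof}

Formula \eqref{work} also shows that the work of an unfinished transfer is $\lesssim Q^{-0.01}$.

\subsection{Proof of Proposition \ref{slot}}
Put $\lambda_0=2^{-101}Q$ and $m_0=\tau Q^{-\eta/4}$.

\smallskip\noindent
{\it Large excess.} Suppose that $\mu(\{q>\lambda_0\}\cap Z)\ge m_0/(2Q)$. Let $Z_i$ be the $iQ^{-1/2}$-neighborhood of $Z$, and let $\alpha_i=\mu(\{q>8^{-i}\lambda_0\}\cap Z_i)$. These numbers lie in $[Q^{-2},1]$ as long as $8^i\le Q^{\eta/20}$. So for some $i$ in this range, $\alpha_{i+1}\le C\alpha_i$ with $C$ depending only on $\eta$. Set
\[
\lambda=\tfrac128^{-i}\lambda_0\ge Q^{1-\eta/10},\qquad g=\lambda\,1_{\{q>2\lambda\}\cap Z_i}.
\]
Removing a part of $g$ of mass $M$ decreases $\Psi$ by at least $\phi'(\lambda)M$.

If $g$ is heavy, apply Lemma \ref{transfer}(b). All but a fraction $Q^{-0.008}$ of the deposit ends where the total density is at most $Q^{1-\eta}$. So $\Psi$ decreases by $\gtrsim M(\log Q)^{-1/3}$.

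Otherwise apply Lemma \ref{transfer}(a). Keep only the squares whose $5\ell$-neighborhood meets $\{q>\lambda/4\}$ in a set of measure at most $C'2^{k/5}/\lambda$ times their attached mass. Since $\alpha_{i+1}\le C\alpha_i$, they carry half of the attached mass if $C'$ is large. Among them choose a subfamily with
\[
\min\bigl(Q^{-0.9},\tfrac122^{-k/5}\lambda\alpha_i\bigr)\le M\lesssim Q^{-0.9}.
\]
In particular $M\gtrsim2^{-2k/5}m_0$. The mass deposited on $\{q>\lambda/4\}$ is $\lesssim2^{-1.2k}MQ/\lambda\lesssim2^{-k}M$. The rest ends where the total density is at most $\lambda/2$. So $\Psi$ decreases by $\gtrsim M(\log Q)^{-4/3}$.

In both cases $\Psi_1$ decreases too, and the decrease of $\Psi$ exceeds the work. We repeat this step as long as the excess is large, and we declare failure once the transferred masses add up to $\tau Q^{\eta/4}$. One flight suffices for this. For the other transfers, $\sum2^{-2k/5}\lesssim Q^{\eta/2}$. Hence the total duration is $o(\tau)$, and the deposits add up to $O(Q^{1-\eta/2})$ in the supremum norm.

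\smallskip\noindent
{\it Small excess.} If the excess becomes small before failure, then $g=(q-\lambda_0)_+1_Z$ has mass at most $m_0$. Follow what is left of $g$ along the flow. It is never heavy, because $m_0<Q^{-0.901}$. Apply Lemma \ref{transfer}(a) to it repeatedly, using all the squares. When its mass falls below $Q\ell^2\Gamma_{k^*}$, which is negligible, delete it.

A transfer of generation $k$ removes at least a fraction $2^{-k/5}$, and it occurs only while the mass is at least $Q\ell^2\Gamma_k$. So there are $\lesssim k2^{k/5}$ such transfers. Summing over $k$, the total time is $\lesssim1/Q$, the displacements are $\lesssim Q^{-1/2}$, and the deposits add up to $O(Q^{1-\eta})$. The changes of $\Psi$, $\Psi_1$ and $E$ are $\lesssim m_0\log Q$.

The particles which were in $Z$ now have $q\le2\lambda_0$. The others enter $Z$ by $O(Q^{1/2}\tau)\ll h$ before the interval ends. This is success. \qed

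\section{Proof of the convergence}\label{sec5}

\subsection{The schedule}
Let $Q_j=2^{100j}$, and let $h_j$ and $\tau_j=2^{-91j}$ be the corresponding values of $h$ and $\tau$. Exhaust $U$ by compact sets $\Kc_1\Subset\Kc_2\Subset\cdots$, with $\Kc_0=\emptyset$. Let $Q^{(m)}$ be an increasing sequence, tending to infinity, of thresholds above which Proposition \ref{slot} and the proof of Lemma \ref{shield} below apply on $\Kc_m$.

Choose a $1$-Lipschitz function $\dd_0$, positive exactly on $U$, with $\dd_0<(Q^{(m+1)})^{-\sigma}$ outside $\Kc_m$. Then $\{\dd_0>Q^{-\sigma}\}$ always lies in a compact set for which $Q$ is above the threshold. We take $\Omega_n$ to contain the supports of $\chi_{\Kc_1},\dots,\chi_{\Kc_n}$, and $J$ so large that $q(0)\le Q_J$.

A {\it call} consists of a time interval, a base index, and a function $\dd(t,x)$ which is $1$-Lipschitz in $x$ and nondecreasing in $t$. The initial call has interval $[0,1]$, a large base index $j_0$ independent of $n$, and $\dd=\min(\dd_0,\dist(\cdot,\Kc_n^c))$.

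A call fills its interval with {\it sweeps}. A sweep is a succession of {\it slots} with indices $J,J-1,\dots$, where a slot of index $j$ lasts $\tau_j$. The sweep ends when a slot fails, when the slot with the base index is completed, or when too little time is left for the next slot. All lengths are multiples of $\tau_J$, so the interval is filled exactly.

In a slot of index $j$ starting at $t_0$, write $Q=Q_j$, $h=h_j$. The {\it zone} of the slot is $\{\dd(t_0)>Q^{-\sigma}\}$. We reserve the vorticity in the zone, and apply Proposition \ref{slot} with
\[
Z=\{\dd(t_0)>Q^{-\sigma}+3h\}.
\]
Choose a cut-off $\chi$ which vanishes outside the zone and equals $1$ on $\{\dd(t_0)\ge Q^{-\sigma}+h\}$, with $|\nabla^i\chi|\le C_0h^{-i}$ for $i=1,2$. If $2j\le J$, the slot runs in parallel a call with the same time interval, with base index $2j$, and with function
\begin{equation}\label{front}
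\dd'=\min\Bigl(\dd,\ \frac h{C_0}\bigl(\tfrac12+Q^{0.6}(t-t_0)-\chi\bigr)\Bigr).
\end{equation}
After each slot of index $J$, we delete $(q-Q_J)_+$.

At any time, the running slots form a chain in which each index is at least twice the preceding one. Thus at most $1/\tau_j$ slots have index $j$. The function $\dd$ of a slot increases at rate at most $Q^{0.3}$. Hence, after a success, $q\le Q_{j-1}$ on the zone of the next slot, as required. We also have $q\le2Q_J$ everywhere.

The ancestors of a slot operate outside its zone. Its descendants operate in $\{\chi<3/4\}$, and they leave a density at least $Q^{1.8}>2Q$ where they remove mass. So in \eqref{split} their removals can be charged to $W$, and we add their deposits to $W$.

We run the construction as long as every slot is shielded and $E\le E(v^0)+1$. The next two subsections improve both conditions. For fixed $n$ all speeds are bounded, so the construction then continues until $t=1$.

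\subsection{Energy and number of failures}
Suppose that only slots of index at least $j_1$ have started by time $t$. Take $s_0=Q_{j_1}^{1/2}$ and sum Proposition \ref{slot}(iii). The bound on $\Psi_1$ shows that the mass deleted at level $Q_J$ is at most $(\Psi_1(0)+C)/\log Q_J$. This tends to $0$ as $J\to\infty$. So does the positive part of its work, because $\rho_\delta*\psi$ is bounded below on $\Kc_n$ independently of $J$. We can therefore arrange that the error tends to $0$ as $n\to\infty$, and that
\begin{equation}\label{energy}
E(v_n(t))\le E(v^0)+Cj_1^{-1/3}+o(1).
\end{equation}
We can always take $j_1=j_0$, and we fix $j_0$ with $Cj_0^{-1/3}<\min(\e,1)/2$. For $t<\tau_j$ we can take $j_1=j$.

Since $\Psi$ is bounded, the number of failures of index $i$ is at most $CQ_i^{-\eta/5}/\tau_i$.

\begin{lemma}\label{gap}
There is $c>0$ such that, for $10j_0\le j\le J$, the set of times at which no running slot has index in $[j/10,j]$ has measure $\lesssim2^{-cj}$.
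\end{lemma}

\begin{proof}
At such a time, a slot of index larger than $j$ is running in a call whose base index is less than $j/5$. There are $\lesssim1/\tau_{j/10}$ such calls. A sweep which ends at index $i$ spends a time $\lesssim\tau_{\max(i,j)}$ at indices larger than $j$.

In these calls, $\lesssim1/\tau_{j/5}$ sweeps reach their base. In each call, a bounded number of sweeps run out of time at a given index $i$, since each lasts at least $\tau_i$ and ends less than $\tau_{i-1}$ before the end of the call. Adding the failures, the measure is
\[
\lesssim\frac{\tau_j}{\tau_{j/5}}+\frac{j\tau_j}{\tau_{j/10}}+\sum_iQ_i^{-\eta/5}\frac{\tau_{\max(i,j)}}{\tau_i}\lesssim2^{-cj}.\qedhere
\]
\end{proof}

\subsection{Finite speed of propagation}
For a given slot, put $\theta_i(t)=Q^{0.6}(t-t_0)+\frac12(1-2^{-i})$. We shall prove that
\begin{equation}\label{DG}
\mm_i:=\sup_tW(\{\chi>\theta_i(t)\})\le8^{2-i}\mm\qquad\text{for all }i\ge0 .
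\end{equation}
This implies that $W$ stays in $\{\chi\le3/4\}$, at a positive distance from $Z^+$.

\begin{lemma}\label{ambient}
Consider a call with function $\dd$ and base index $j_b$. Assume \eqref{DG} for its slots and their descendants. Let $\nu_t$ be the ambient vorticity on $\{\dd(t)>s\}\cap\Kc$, where $0<s\le1/2$. There are absolute constants $C,c>0$ such that
\[
\int\|\nu_t\|_m^2\,dt\lesssim2^{-cm}\qquad\text{for }m\ge C\bigl(j_b+\log(1/s)\bigr).
\]
\end{lemma}

\begin{proof}
Fix $l\ge m$ and let $j=\lfloor l/100\rfloor$. It suffices to show that $\nu_t(S)\lesssim2^{-cl}$ for all squares of side $2^{-l}$, outside a set of times of measure $\lesssim2^{-cl}$. If $j>J$, this follows from $q\le2Q_J$. Otherwise, by Lemma \ref{gap}, we may assume that a slot with level $Q'\in[Q_j^{1/10},Q_j]$ is running. It belongs to the call or descends from it, and $2Q'^{-\sigma}<s$.

Where its cut-off equals $1$, we have $q\le2Q'$. Elsewhere its function is at most $2Q'^{-\sigma}$. At such a point of $\{\dd>s\}$, one of the second arguments in \eqref{front} is therefore at most $2Q'^{-\sigma}$, for an intermediate slot of the chain. That slot has $Q^2\le Q'$, hence $h\ge Q'^{-3\sigma/4}$, and the point lies in its set $\{\chi\ge\theta_\infty-2C_0Q'^{-\sigma/4}\}$. By \eqref{DG}, its measure $W$ has mass $\lesssim Q'^{-3\sigma/4}$ there. Its reserved density is at most $2Q'$.

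The chain has $\lesssim\log Q'$ intermediate slots. We conclude that
\[
\nu_t(S)\lesssim Q'4^{-l}+Q'^{-\sigma/2}\lesssim2^{-cl}.\qedhere
\]
\end{proof}

\begin{lemma}\label{shield}
Every slot satisfies \eqref{DG}.
\end{lemma}

\begin{proof}
We use downward induction on the index of the slot and, for each slot, induction on $i$. The cases $i\le2$ are trivial. Assume \eqref{DG} up to $i$, and put $s=h2^{-i}$. Let $\varphi=\Theta(2^{i+2}(\chi-\theta_i))$, where $\Theta$ increases smoothly from $0$ to $1$ on $[0,1]$. Initially $\int\varphi\,dW=0$, and $\mm_{i+1}\le\sup_t\int\varphi\,dW$.

Let $W'$ be the restriction of $W$ to $\{\chi>\theta_{i-1}\}$. On $\supp\nabla\varphi$, the velocity created by everything except $W'$ is
\[
\lesssim Q^{1/2}+h^{-1}\Bigl(\mm+\sum_{l<i}2^l\mm_l\Bigr)\lesssim Q^{1/2}.
\]
Since $Q^{1/2}/h\ll Q^{0.6}$, its contribution to $\frac d{dt}\int\varphi\,dW$ is absorbed by $\partial_t\varphi$. We symmetrize the contribution of $W'$ and use \eqref{sym}. It is
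\[
\lesssim s^{-2}\mm_{i-1}^2+s^{-1}\iint_{x\in\supp\nabla\varphi}\Lambda\,dW'dW' .
\]
Write $\Lambda\le m+(\Lambda-m)_+$ with $m=\lceil C_1\log(1/s)\rceil$. The first part is absorbed in $s^{-2}\mm_{i-1}^2$. The second only involves points where $\dd'$ is comparable to $s$, and we estimate it with \eqref{tail}.

If $C_1$ is large, Lemma \ref{ambient} applied to the parallel call bounds the time integral of the ambient part by $Cs^{11}$. If there is no parallel call, the same bound follows from $q\le2Q_J\le2Q^2$. A parcel meeting this region belongs to a slot with $Q'^{-\sigma}\lesssim s$. By Proposition \ref{slot}(i), the seminorms of these parcels add up to $O(s^{40})$.

Residuals and moves affect $\int\varphi\,dW$ only if $s\gtrsim Q_J^{-\sigma}$, and then they are negligible. Deletions decrease it. Altogether,
\[
\mm_{i+1}\lesssim\tau h^{-2}4^i\mm_{i-1}^2+s^{10}\lesssim(\tau h^{-2}+h^{10})16^{-i}.
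\]
For large $Q$ this is at most $8^{1-i}\mm$.
\end{proof}

\subsection{Passing to the limit}
Write $\om_n$ for the $n$-th approximate vorticity. Apply Lemma \ref{ambient} to the initial call. For the parcels, note that $\sum_j\min(\varpi_{Q_j}(m),CQ_j^{-0.004})\to0$ as $m\to\infty$. We obtain
\begin{equation}\label{compact}
\lim_{m\to\infty}\limsup_{n\to\infty}\int_0^1\|1_\Kc\,\om_n(t)\|_m^2\,dt=0\qquad\text{for every compact }\Kc\subset U .
\end{equation}

Let $\Phi=-\nabla^\perp\varphi$ be a test field, and now let $\Kc\subset\Omega$ be a compact neighborhood of its support. Since the error tends to zero, \eqref{loc} gives
\begin{multline}\label{approx}
\int(v_n(t)-v^0)\cdot\Phi\,dx=\int_0^t\!\iint T_\delta\,d(\chi_\Kc\om_n)\,d(\chi_\Kc\om_n)\,ds\\
+\int_0^t\!\int\nabla\varphi\cdot u_\Kc\,d\om_n\,ds+o(1),
\end{multline}
where
\[
T_\delta(x,y)=\tfrac12\bigl(\nabla\varphi(x)\cdot K_\delta(x,y)+\nabla\varphi(y)\cdot K_\delta(y,x)\bigr).
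\]
By \eqref{sym}, $|T_\delta|\lesssim1+|\beta(x)|\Lambda$. By \eqref{noatom}, the time integrands in \eqref{approx} are bounded. Along a subsequence, $v_n(t)$ therefore converges weakly in $\Hc$ for every $t$, to a weakly continuous $v(t)$. Then $\om_n(t)$ converges vaguely to $\om(t)=\curl v(t)$, which is nonnegative with mass at most $\mm$, and $u_\Kc(t)$ converges uniformly on $\Kc$.

Off the diagonal, $T_\delta\to T_0$ locally uniformly. The contribution of $\{|x-y|<\varrho\}$ is small as $\varrho\to0$, uniformly for large $n$, for three reasons:
\begin{itemize}
\item the bounded part of $T_\delta$ is controlled by the second estimate in \eqref{noatom};
\item the logarithmic part on $\{|\beta|<\epsilon\}$ is $O(\epsilon)$, by the first estimate in \eqref{noatom};
\item on $\{|\beta|\ge\epsilon\}$ it is controlled by \eqref{compact} and \eqref{tail}.
\end{itemize}
Hence \eqref{approx} passes to the limit, with $\delta=0$.

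If $\chi_\Kc\om$ is smooth, the limiting time integrand equals
\[
\int\om\,v\cdot\nabla\varphi\,dx=\int(bv\otimes v):\nabla(\Phi/b)\,dx .
\]
In general we mollify $\chi_\Kc\om$. The velocities converge strongly in $L^2(\Kc)$, and the double integrals converge by domination, because the logarithmic energy is finite. This proves \eqref{weak}.

Finally, \eqref{energy} gives $E(v(t))\le E(v^0)+\e/2$ on $[0,1]$, and $\limsup_{t\to0}E(v(t))\le E(v^0)$. With weak continuity, this yields strong convergence as $t\to0$. Theorem \ref{main} is proved. Theorem \ref{axi} is deduced in Appendix \ref{appB}.

\section{Non-uniqueness}

We now prove Theorem \ref{nonuniq}. Let $g\ne0$ be the restriction of $\om^0$ to a compact subset of a chart in $U$. Take $Q\ge\sup(\om^0/b)$ large, and place the grid so that $g1_{\Gc'}\ne0$. By martingale convergence, the averages of $g1_{\Gc'}$ on the $k$-cells around some point have a positive limit. Hence some $k_0$-cell, with $k_0\ge k_*$, carries a reduced mass at least $2\Gamma_{k_0}$ in $\Gc'$.

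In each approximation, start from $1_{\Omega_n}\om^0$ without mollification. Condense and evaporate this one cell, beginning at $t=0$, and do nothing else. The ambient density is at most $2Q$ everywhere, so \eqref{calm} holds. The energy stays bounded by \eqref{work}, and \eqref{compact} follows from Proposition \ref{cascade}(iii). As above we obtain a Delort solution on $[0,1]$, which we continue by Theorem \ref{main}.

At a time interior to the operation, the parcel consists of a bounded number of rings. By Lemma \ref{ring}, for every $i$ its limit is carried by $CN^i$ balls of radius at most $\exp(-(N/3)^i)$. The singular part of $\curl v(t)$ therefore has mass exactly $M=Q\ell^2\Gamma_{k_0}$ at these times, and it vanishes at all other times in $[0,1]$. Since $0<M\le Q^{-0.9}$ and $Q$ is arbitrarily large, we obtain infinitely many different solutions. \qed

\appendix

\section{Control of the collinear equilibrium}\label{appA}

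Let $\xi_1<\dots<\xi_N$ be the zeros of the $N$-th Hermite polynomial. They satisfy $\sum\xi_j=0$ and Stieltjes' relations $\sum_{l\ne j}(\xi_j-\xi_l)^{-1}=\xi_j$; see \cite[Section 6.7]{Sz}. For a unit vector $\mathbf t$, consider on the space $\sum y_j=0$ the system
\begin{equation}\label{pv}
\dot y_j=\frac1{2\pi N}\sum_{l\ne j}\frac{(y_j-y_l)^\perp}{|y_j-y_l|^2}+a_j\mathbf t+f_j,\qquad\sum a_j=0,\quad\sum f_j=0 .
\end{equation}
For $a=f=0$, the circle $\Cc=\{(\xi_j\mathbf n)_j:|\mathbf n|=1\}$ is an orbit of period $T_0=4\pi^2N$.

\begin{lemma}\label{control}
Let $y^0,y^1$ be within a sufficiently small distance $\vartheta$ of $\Cc$. There are $T\in[T_0,2T_0]$ and $a\in C_c^1((0,T))$, with $\|a\|_{C^1}\lesssim\vartheta$, having the following property. Whenever $|f|\le\vartheta$, the solution starting from $y^0$ stays within $O(\vartheta)$ of $\Cc$, and $|y(T)-y^1|\lesssim\sup|f|$.
\end{lemma}

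\begin{proof}
Choose $T$ so that the periodic orbit joins the points of $\Cc$ nearest to $y^0$ and $y^1$. We claim that the linearization along this orbit is controllable. If it is not, there is a nonzero adjoint solution whose components are all orthogonal to $\mathbf t$ at all times. The system is Hamiltonian, so rotating these components by $\pi/2$ gives a solution $(z_j(t)\mathbf t)_j$ of the linearized system, with $\sum z_j=0$. The component of that system along $\mathbf t^\perp$ reads
\[
\bigl(1-2(\mathbf t\cdot\mathbf n(t))^2\bigr)\sum_{l\ne j}\frac{z_j-z_l}{(\xi_j-\xi_l)^2}=0 .
\]
At a time when the first factor does not vanish, multiply by $z_j$ and sum over $j$. All the $z_j$ are equal, hence zero, which is a contradiction.

Thus a finite-dimensional space of smooth compactly supported controls is mapped isomorphically onto the final states of the linearization. The inverse function theorem gives the result for $f=0$, and Gronwall's lemma gives it in general. The constants are uniform by compactness.
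\end{proof}

\section{The weak formulation across the axis}\label{appB}

Take $\Omega=\{(z,r):r>0\}$ and $b=r$. Here $\Hc$ is the closure of $r^{-1}\nabla^\perp C_c^\infty(\Omega)$. Its elements are divergence free in $\R^3$ and are determined by their vorticity. Let $G$ and $K$ now be the classical axisymmetric Green function and Biot--Savart kernel. The solution of Theorem \ref{main} then satisfies $v=\int K\,d\om$ and $\iint G\,d\om\,d\om=2E(v)$. It remains to allow test fields which do not vanish near the axis.

By symmetry, it suffices to consider axisymmetric test fields without swirl. They have the form $\Phi=-r^{-1}\nabla^\perp\varphi$, with $\varphi/r^2$ smooth up to the axis and of bounded support. For such fields,
\[
\int_{\R^3}u\otimes u:\nabla\Phi\,dx=2\pi\iint T_0\,d\om\,d\om .
\]
This is classical for $\om\in C_c^\infty(\Omega)$, and it extends by truncation and mollification thanks to the bound below.

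Replace $\varphi$ by $\varphi\,\Theta(r/\epsilon-1)$. Uniformly in $\epsilon$, the new function has Hessian $O(1)$, gradient $O(r)$ and $z$-derivative $O(r^2)$. We have $|K(x,y)|\lesssim|x-y|^{-1}$ on the whole half-plane \cite[(2.11)]{GS}. Let $r$ be the smaller of the two radial coordinates of $x$ and $y$. If $|x-y|\ge r/2$, it follows that $|T_0|\lesssim1$. If $|x-y|<r/2$, then \eqref{K} and scaling give
\[
K(x,y)+K(y,x)=\frac{e_z}{2\pi r}\log\frac r{|x-y|}+O(1/r),\qquad G(x,y)\gtrsim r\log\frac r{|x-y|}.
\]
Hence $|T_0|\lesssim1+G$ everywhere, uniformly in $\epsilon$. We may let $\epsilon\to0$ in \eqref{weak} by dominated convergence, which proves Theorem \ref{axi}.

\end{document}
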